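# A Construction of Higher Rank Haagerup Subfactors

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct infinite series of finite depth subfactors which behave like projective spaces over a field with an irrational number $q$ of elements. The input is a Haagerup–Izumi subfactor for $\mathbb Z/N$ with $N$ odd. Its index is $1+q$, where $q=\frac{N+\sqrt{N^2+4}}{2}$. For every $k$ we obtain a unitary fusion category whose simple objects and dimensions follow Green's description of the characters of $GL_k(\mathbb F_q)$. We also obtain a subfactor of index $1+q+\dots+q^{k-1}$, and we determine its principal graph. The case $N=3$, $k=2$ is the Haagerup subfactor, and the case $N=1$, $k=3$ is "2D2". The simple objects are counted by means of Frobenius–Schur indicators.

## Chapter 1. Introduction

The subject of this paper is a family of subfactors of index $1+q+\dots+q^{k-1}$, where $q$ is a real quadratic unit.

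The exceptional subfactors of small index were found one at a time. Their planar algebras were also built one at a time, by Peters [Pe] for the Haagerup subfactor [AH] and by Han [Ha] for "2221". The question behind this work is whether such examples belong to infinite series. Izumi [Iz] proposed a series through each of these two examples by varying the group of invertible objects, and Evans and Gannon [EG] found further members of the Haagerup series. At the level of fusion categories both series are now known to be infinite. This is due to Radchenko and Wheeler [RW] for "2221", and to Huang [Hu] and Gannon, Schopieray and Yadav [GSY] for Haagerup.

We show that the Haagerup series has a second parameter, the rank. For $q=\frac{3+\sqrt{13}}2$ the Haagerup subfactor has index $q+1$, and one of its even parts has simple objects of dimensions $1,\ q,\ q+1,\ q-1$. These are the formulas for the size of the projective line and for the character degrees of $GL_2(\mathbb F_q)$.

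Our main result, Theorem 4.1, extends this pattern to $GL_k$ for all $k$. The Frobenius orbits in Green's classification [Gr] are replaced by the finite orbits of a hyperbolic automorphism of the torus. For example, the golden ratio and $k=3$ give the principal graph

```
                      (1,1)
                     /     \
(3) --- (2) --- (2,1)       (1,1,1) --- ∅ --- C
                     \     /
                       (1)
```

where $C$ is an orbit of length three. This is the graph "2D2" at index $3+\sqrt5$ [MP]. The required input is known to exist for $N=1,3,5,7,9$, so the theorem gives five infinite series unconditionally. To our knowledge all members with $k\ge3$ other than "2D2" are new.

Several ideas come from elsewhere. We first build an auxiliary category whose fusion ring is a Yokonuma–Hecke algebra [Yo]. The method is the classical proof of the basis theorem for Hecke algebras, by commuting left and right operators, lifted to connections in the sense of Ocneanu [Oc]. For $N=1$ and $k=3$, such a quotient of the free product of two Fibonacci categories appears in [Li, IMP]. We then pass to bimodules over an algebra $\bigoplus_wT_w$, whose class in the Hecke algebra was studied by Lusztig [Lu]. The analysis of these bimodules follows Zelevinsky's proof [Ze] of Green's theorem, and the final count imitates Gow's formula [Go] for the sum of the character degrees. Fusion rings which interpolate $\operatorname{Rep}PSL_2(\mathbb F_q)$ to other integers $q$ were studied in [LPR].

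Chapter 2 lists the results we quote. Chapter 3 defines the graphs and states two numerical identities, which are proved in the Appendix. Chapter 4 states the main theorem and introduces the generators. Chapters 5 and 6 prove their quadratic and braid relations. Chapter 7 constructs the algebra and its bimodule category, and Chapter 8 identifies the simple objects and the principal graph.

## Chapter 2. Background on Fusion Categories

Throughout, $N$ is odd, $A=\mathbb Z/N$, and $q>1$ satisfies $q^2=Nq+1$. We put
$$[j]=\frac{q^j-1}{q-1},\qquad [k]!=[1][2]\cdots[k],\qquad \psi_k=\prod_{i=1}^k(q^i-1).$$
Tensor products are often written by juxtaposition.

**Definition 2.1.** A *Haagerup–Izumi datum* is a unitary fusion category $\mathcal C$ with simple objects $a$ and $a\rho$ for $a\in A$, together with a Q-system structure on $1\oplus\rho$. We require that the invertible objects span $\mathrm{Hilb}_A$ with trivial associator, and that
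$$\rho\, a\cong(-a)\,\rho,\qquad \rho^2\cong1\oplus\bigoplus_{a\in A}a\rho .$$

Thus $\rho$ has dimension $q$. For $N=1$ this is the Fibonacci category with the algebra $\rho\otimes\rho$. Such data exist for $N=3,5$ by [Iz] and for $N=7,9$ by [EG].

**Fact 2.2** ([CGGH], [Mü], [EGNO], [Po]). Let $\mathcal T$ be a unitary fusion category with dimension function $d$. Let $B\in\mathcal T$ be an algebra such that $\operatorname{Hom}(1,B)=\mathbb C$ and the pairing $B\otimes B\to B\to1$ is nondegenerate.1. $B$ is isomorphic to a Q-system. Bimodules between such algebras form a unitary 2-category with duals, and $d(X\otimes_BY)=d(X)d(Y)/d(B)$.
2. The $B$-$B$ bimodules form a unitary fusion category, with $\dim\pi=d(\pi)/d(B)$. It has the same global dimension and the same Drinfeld center as $\mathcal T$.
3. If $B'\subset B$ is a subalgebra of the same kind, then the $B$-$B'$ bimodule $B$ generates the standard invariant of an irreducible hyperfinite subfactor of finite depth and index $d(B)/d(B')$. Its principal graph is the component of the unit in the graph of restriction from simple $B$-$B$ bimodules to simple $B$-$B'$ bimodules.

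**Fact 2.3** ([NS, Theorem 4.1]). Let $\varepsilon(X)\in\{0,\pm1\}$ be the second Frobenius–Schur indicator of a simple object $X$ of $\mathcal T$. Then
$$\sum_X\varepsilon(X)d(X)=\frac1{\dim\mathcal T}\sum_Z\vartheta_Z^2\,d(Z)^2,$$
where $Z$ runs over the simple objects of the center and $\vartheta_Z$ is the twist. In particular, the left side is the same for $\mathcal T$ and for its category of $B$-$B$ bimodules.

Let $\Lambda$ be the Hopf algebra of symmetric functions over $\mathbb Z$, with the notation $s_\lambda,e_j,h_j,p_j$ of [Ma].

**Fact 2.4** (Zelevinsky [Ze, §§2–4]). Let $\mathcal R$ be a connected graded Hopf algebra over $\mathbb Z$ with a homogeneous orthonormal basis. Suppose that the product and coproduct are adjoint and have nonnegative structure constants. Call a primitive basis element *cuspidal*. Then $\mathcal R\cong\bigotimes_o\Lambda$, with one factor for each cuspidal $o$, and $o$ corresponds to $p_1$ in its factor. The basis elements are the products of Schur functions. In each factor the identification is unique up to transposing all partitions.

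## Chapter 3. The Graphs $H_{N,k}$

Let $\eta=\left(\begin{smallmatrix}N&1\\1&0\end{smallmatrix}\right)$ act on $\mathbb R^2/\mathbb Z^2$, and let $\mathcal O$ be the set of its finite orbits. The fixed points are the points $(a/N,a/N)$, and we identify them with the elements $a\in A$. For an orbit $o$, let $|o|$ be its length and let $\omega(o)\in A$ be the sum of its points.

**Definition 3.1.** A *label* is a function $\lambda$ from $\mathcal O$ to partitions, almost all of whose values are empty. Its *size* and *charge* are
$$\|\lambda\|=\sum_o|o|\,|\lambda(o)|,\qquad \omega(\lambda)=\sum_o|\lambda(o)|\,\omega(o).$$
For a label of size $k$ we set
$$d_\lambda=\psi_k\prod_{o\in\mathcal O}\frac{q^{|o|\,n(\lambda(o))}}{\prod_{h}(q^{|o|h}-1)} .$$
Here $h$ runs over the hook lengths of $\lambda(o)$, and $n(\mu)=\sum_i(i-1)\mu_i$.

This is Green's degree formula. By [Ma, I.3, Example 2],
$$\frac{d_\lambda}{\psi_k}=\prod_os_{\lambda(o)},\qquad\text{where in the factor } o \text{ we substitute }\quad p_j=\frac{(-1)^{j-1}}{q^{j|o|}-1}.\tag{3.1}$$

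**Definition 3.2.** The even vertices of $H_{N,k}$ are the labels of size $k$ and charge $0$. The odd vertices are all labels of size less than $k$. An even vertex $\lambda$ and an odd vertex $\mu$ are joined by one edge if each $\mu(o)$ is obtained from $\lambda(o)$ by removing at most one box from each row. The root is the label with the partition $(k)$ at the fixed point $0$.

**Lemma 3.3.** The graph $H_{N,k}$ is connected.

*Proof.* Let $\mu\neq\emptyset$ be an odd vertex. Add $k-\|\mu\|$ rows of length one at fixed points, chosen so that the charge becomes $0$. Then remove the last box of every row. This gives an odd vertex of smaller size, so every odd vertex is connected to $\emptyset$. Every even vertex has a neighbor. ∎

**Example 3.4.** For $N=1$, the numbers of orbits of lengths $1,2,3,4,5$ are $1,0,1,1,2$. The graph $H_{1,3}$ is drawn in Chapter 1. The graph $H_{1,4}$ has seven even vertices, with
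$$d_\lambda=1,\quad1+\sqrt5,\quad4+2\sqrt5,\quad5+2\sqrt5,\quad5+2\sqrt5,\quad9+4\sqrt5,\quad11+5\sqrt5 .$$

Write $\ell(w)$ for the length of a permutation and $\operatorname{cyc}(w)$ for its number of cycles. The next statement is proved in the Appendix.

**Proposition 3.5.** Summing over the labels of size $k$, we have
$$\sum_\lambda d_\lambda^2=N^k\sum_{w\in S_k}q^{2\ell(w)},\qquad \sum_\lambda d_\lambda=\sum_{y\in S_k,\ y^2=1}N^{\operatorname{cyc}(y)}q^{\binom k2-\ell(y)}.$$

## Chapter 4. The Generators $T_s$

**Theorem 4.1.** Suppose that a Haagerup–Izumi datum for $\mathbb Z/N$ is given. For every $k\ge2$ there is a unitary fusion category $\mathcal G_k$ with the following properties.

1. Its simple objects $\pi_\lambda$ are indexed by the labels of size $k$, and $\dim\pi_\lambda=d_\lambda$.
2. Its fusion ring is commutative, and the charge defines a grading by $A$.
3. Its charge zero part is an even part of an irreducible hyperfinite subfactor with index $1+q+\dots+q^{k-1}$ and principal graph $H_{N,k}$.

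The proof ends in Chapter 8. We begin by placing a copy of $\mathcal C$ at each simple root of $GL_k$.

**Notation 4.2.** Let $W=S_k$, with simple reflections $S=\{s_1,\dots,s_{k-1}\}$, and let $D=A^k$. Let $\mathcal V$ be the category of finite dimensional Hilbert spaces graded by weights in $D$, treated as strict. Permuting the coordinates of the weights gives an action $x\mapsto{}^wx$ of $W$.

For $i\ne j$, let $\alpha_{ij}(a)\in D$ have $a$ in place $i$, $-a$ in place $j$, and zeros elsewhere. Let $\tau_{ij}\in\mathcal V$ have an orthonormal basis $v_a$, $a\in A$, with $v_a$ of weight $\alpha_{ij}(a)$. Then ${}^w\tau_{ij}=\tau_{w(i)w(j)}$. For $s=s_i$ we write $\alpha_s=\alpha_{i,i+1}$ and $\tau_s=\tau_{i,i+1}$.

The *crossing* is the map
$$c:\tau_{ij}\,x\longrightarrow{}^{(i\,j)}x\;\tau_{ij},\qquad v_a\otimes\xi\longmapsto\xi\otimes v_{a+t_i-t_j}\quad(\xi\text{ of weight }t).$$
It is natural and multiplicative in $x$. By composing crossings, any word in the $\tau_{ij}$ crosses $x$. We call a map between sums of such words *central* if it commutes with these crossings.

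On words we write $\sigma_m$ for the crossing of the letters in positions $m$ and $m+1$, or just $\sigma$ if there are two letters. The $\sigma_m$ satisfy the braid relations. A central map on one letter slides through any crossing, with its indices permuted when necessary.

Since $N$ is odd, $D=\alpha_s(A)\times D^s$, where $D^s$ is the subgroup fixed by $s$. Put
$$\mathcal K_s=\mathcal C\boxtimes\mathrm{Hilb}_{D^s}=\mathcal V\oplus\mathcal V\,T_s,\qquad T_s=\rho,\qquad B_s=1\oplus T_s .$$
For the rest of this chapter we abbreviate $T=T_s$, $\tau=\tau_s$ and $\tau'={}^s\tau$.

**Lemma 4.3.** There are unitary identifications $Tx={}^sx\,T$, natural and multiplicative in $x\in\mathcal V$. There is also a unitary $T^2\cong1\oplus\tau T$ which carries the resulting identification $T^2x=xT^2$ to $\mathrm{id}\oplus(c\otimes\mathrm{id}_T)$.

*Proof.* We may take $x\in\mathrm{Hilb}_A$. The first claim holds because $H^2(A,U(1))=0$.

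On the summand $1$ of $T^2$, the identification $T^2x=xT^2$ is given by a character $\chi$ of $A$. The summands $T\otimes1$ and $1\otimes T$ of $T^3$ then carry $\chi$ and $\chi^{-1}$. They are not orthogonal, since $T$ is self-dual. Hence $\chi^2=1$, and so $\chi=1$.

On the summand $\tau T$, passing $\alpha_s(b)$ moves the line of weight $\alpha_s(a)$ to the line of weight $\alpha_s(a+2b)$. This action of $A$ permutes the lines simply transitively. We take the orbit of one unit vector as the basis. ∎

We make these choices once in $\mathcal C$ and use them for every $s$. Reducing $T^3$ in the two possible orders gives
$$T(TT)\cong\tau'\oplus(1\oplus\tau'\tau)T,\qquad (TT)T\cong\tau\oplus(1\oplus\tau\tau)T .$$
The passage from the first decomposition to the second consists of two unitaries
$$f:\tau'\to\tau,\qquad F:1\oplus\tau'\tau\to1\oplus\tau\tau .$$
We write $F^{ij}$ for the map $F$ with $\tau=\tau_{ij}$, and $f_m$ for $f$ applied to the $m$-th letter of a word. In formulas containing $F$, the maps $f_m$ and $\sigma_m$ act as the identity on the summand coming from $1$.

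**Lemma 4.4.** The maps $f$ and $F$ are central, and $f(v_a)=v_{-a}$. On $1\oplus\tau\tau'$ we have
$$F\circ f_2\circ{}^sF=f_2\,\sigma^{-1}f_2.\tag{4.1}$$

*Proof.* Centrality follows from Lemma 4.3. It forces $f(v_a)=\zeta v_{-a}$ for a scalar $\zeta$.

Consider the product of $B_s$ on $TT$. Its component $TT\to1$ is nonzero by nondegeneracy. Its component $TT\to T$ is also nonzero, since otherwise associativity would make $T$ invertible. Associativity of the maps $T^3\to1$ now gives $f(v_0)=v_0$.

Equation (4.1) is the pentagon identity on the part of $T^4$ lying in $\mathcal V$. Along the path
$$T(T(TT)),\qquad T((TT)T),\qquad (T(TT))T,\qquad ((TT)T)T,$$
this part is successively $1\oplus\tau\tau'$, $1\oplus\tau'\tau'$, $1\oplus\tau'\tau$ and $1\oplus\tau\tau$. The three maps are ${}^sF$, $f_2$ and $F$.

The other path passes through $(TT)(TT)$, where the part is $1\oplus\tau\tau'$. Its two maps are $\sigma^{-1}f_2$ and $f_2$. The crossing appears because the letter $\tau$ produced by the right pair has to be moved past the letter produced by the left pair. ∎

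## Chapter 5. Quadratic Relations

Let $\mathcal M=\bigoplus_{w\in W}\mathcal V\langle w\rangle$ be the direct sum of one copy of $\mathcal V$ for each permutation. For $y\in\mathcal V$ and $s,u\in S$ define endofunctors of $\mathcal M$ by
$$\begin{aligned}
L_y(x\langle w\rangle)&=yx\langle w\rangle,& L_s(x\langle w\rangle)&={}^sx\,\langle sw\rangle\ \oplus\ \{\,{}^sx\,\tau_s\,\langle w\rangle\,\},\\
R_y(x\langle w\rangle)&=x\,{}^wy\,\langle w\rangle,& R_u(x\langle w\rangle)&=x\,\langle wu\rangle\ \oplus\ \{\,x\,{}^{wu}\tau_u\,\langle w\rangle\,\}.
\end{aligned}$$
A term in braces is present only at a descent, that is, when $sw<w$ or $wu<w$ respectively.

**Definition 5.1.** A *connection* is a $*$-functor $L:\mathcal M\to\mathcal M$ together with natural unitaries $LR_u\to R_uL$ for $u\in S$ and $LR_y\to R_yL$ for $y\in\mathcal V$. The latter are required to be natural and multiplicative in $y$. A morphism of connections is a natural transformation commuting with these unitaries.

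Under composition, connections form a $C^*$-monoidal category $\mathcal N$. Every simple object of $\mathcal M$ is obtained from $\langle1\rangle$ by applying the functors $R_y$ and $R_u$. Hence *a morphism of connections is determined by its value at $\langle1\rangle$*.

Each $L_y$ is a connection with identity structure maps. For $L_s$, the map $L_sR_y\to R_yL_s$ is the identity on the first summand and $c^{-1}$ on the summand in braces. We define $\gamma_{s,u}:L_sR_u\to R_uL_s$ at $\langle w\rangle$ as follows, and at $x\langle w\rangle$ by tensoring with ${}^sx$.

* **(a)** Suppose $sw>w$ or $wu>w$. Then the two objects are equal, and $\gamma_{s,u}$ is the identity.
* **(b)** Suppose $sw<w$, $wu<w$ and $sw\ne wu$. Then the two objects differ only in the coefficient of $\langle w\rangle$. There we use $\sigma^{-1}:{}^{swu}\tau_u\,\tau_s\to\tau_s\,{}^{wu}\tau_u$.
* **(c)** Suppose $sw=wu<w$. Then ${}^{wu}\tau_u=\tau_s$. We use $f$ on the coefficient of $\langle sw\rangle$ and $F$ on the coefficient of $\langle w\rangle$.

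For $J\subset S$, the same definitions with $W_J$ and $J$ in place of $W$ and $S$ give categories $\mathcal M_J$ and $\mathcal N_J$.

**Lemma 5.2.** There is a monoidal functor $\mathcal N_J\to\mathcal N$ sending $L_y$ to $L_y$, and $L_s$ to $L_s$ for $s\in J$.

*Proof.* The category $\mathcal M$ is a sum of copies of $\mathcal M_J$, one for each coset $W_Jm$ with $m$ of minimal length. Let a connection on $\mathcal M_J$ act on each copy.

On the copy indexed by $m$, the functor $R_y$ acts as $R_{{}^my}$. For $u\in S$ there are two possibilities. If $mu=u'm$ with $u'\in J$, then $R_u$ acts as $R_{u'}$. Otherwise $mu$ is minimal in its coset, and $R_u$ is the identity functor into the copy indexed by $mu$, plus $R_y$ with $y={}^{mu}\tau_u$ when $mu<m$.

In every case the structure maps on $\mathcal M_J$ supply the structure maps on $\mathcal M$, compatibly with composition and with morphisms. For $L_s$ they reproduce (a), (b) and (c). ∎

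**Corollary 5.3.** There is a tensor functor $\mathcal K_s\to\mathcal N$ with $y\mapsto L_y$ and $T_s\mapsto L_s$. In particular $L_s$ is self-dual, and
$$L_sL_y\cong L_{{}^sy}L_s,\qquad L_sL_s\cong1\oplus L_{\tau_s}L_s .$$

*Proof.* Identify $\mathcal M_{\{s\}}$ with $\mathcal K_s$. By the definition of $f$ and $F$, the functors $L$ and $R$ become left and right multiplications, and the structure maps become the associator. Apply Lemma 5.2. ∎

There is also a right-handed version. If $mu>m$, identify $\mathcal V\langle m\rangle\oplus\mathcal V\langle mu\rangle$ with $\mathcal K_u$ by
$$x\langle m\rangle\mapsto{}^{m^{-1}}x,\qquad x\langle mu\rangle\mapsto{}^{m^{-1}}x\,T_u.$$
Then $R_y$ and $R_u$ become right multiplications. So $\mathcal M$ is a free right $\mathcal K_u$-module on the objects $\langle m\rangle$ with $mu>m$.

**Lemma 5.4.** The structure maps make $L_s$ a right $\mathcal K_u$-module functor.

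*Proof.* If $sm=mu$, then on the summand indexed by $m$ the functor $L_s$ is left multiplication by $T_u$. Otherwise it is the identity functor into the summand indexed by $sm$, plus $x\mapsto{}^sx\,\tau_s$ when $sm<m$. The crossing identifies this last functor with left multiplication by ${}^{m^{-1}}\tau_s$. Since $c$ is multiplicative, this identification turns the maps $c^{-1}$ into identities. In all cases the structure maps are therefore associators of $\mathcal K_u$. ∎

## Chapter 6. Braid Relations

If $W_J=S_a\times S_b$, then $\mathcal M_J$ with all its structure is the Deligne product of the corresponding categories for $S_a$ and $S_b$. By Lemma 5.2, $L_sL_r\cong L_rL_s$ whenever $s$ and $r$ commute.

**Proposition 6.1.** If $s$ and $r$ are adjacent simple reflections, then $L_sL_rL_s\cong L_rL_sL_r$.

*Proof.* By Lemma 5.2 we may work in $\mathcal N_{\{s,r\}}$. Number the coordinates so that $s=s_1$ and $r=s_2$, and put $z=srs$.

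We construct an isomorphism $\Phi:L_sL_rL_s\to L_rL_sL_r$. Let $\Phi$ be the identity at $\langle1\rangle$. If $wu>w$, commutation with $R_u$ at $\langle w\rangle$ dictates the value of $\Phi$ at $\langle wu\rangle$. Commutation with the $R_y$ then dictates its value everywhere. The only ambiguity is at $\langle z\rangle$, which is reached along two reduced words.

Suppose that the two values at $\langle z\rangle$ agree. By Lemma 5.4 and freeness, there is a right $\mathcal K_u$-module transformation which agrees with $\Phi$ at every $\langle m\rangle$ with $mu>m$. It then agrees with $\Phi$ at $\langle mu\rangle$, hence everywhere. So $\Phi$ commutes with $R_u$ and is a morphism of connections.

It remains to compare the two values. For words $\mathbf s,\mathbf u\in\{srs,rsr\}$, let
$$\Gamma(\mathbf s,\mathbf u):\ L_{\mathbf s}\langle z\rangle=L_{\mathbf s}R_{\mathbf u}\langle1\rangle\longrightarrow R_{\mathbf u}L_{\mathbf s}\langle1\rangle=R_{\mathbf u}\langle z\rangle$$
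be the composite of the nine maps $\gamma$. We must show that
$$\Gamma(rsr,srs)^{-1}\,\Gamma(srs,srs)=\Gamma(rsr,rsr)^{-1}\,\Gamma(srs,rsr).\tag{6.1}$$

Write $(ij)$ for $\tau_{ij}$. In all four objects the coefficients of $\langle1\rangle,\langle s\rangle,\langle r\rangle$ are $1,(12),(23)$. The other coefficients are as follows.

| | $\langle sr\rangle$ | $\langle rs\rangle$ | $\langle z\rangle$ |
|---|---|---|---|
| $L_{srs}\langle z\rangle$ | $(23)(12)$ | $(23)(13)$ | $(13)\oplus(23)(13)(12)$ |
| $L_{rsr}\langle z\rangle$ | $(12)(13)$ | $(12)(23)$ | $(13)\oplus(12)(13)(23)$ |
| $R_{srs}\langle z\rangle$ | $(23)(12)$ | $(23)(13)$ | $(13)\oplus(23)(12)(23)$ |
| $R_{rsr}\langle z\rangle$ | $(12)(13)$ | $(12)(23)$ | $(13)\oplus(12)(23)(12)$ |

In $\Gamma(srs,srs)$, only the exchange of the outermost $L_s$ and $R_s$ meets two descents. It does so on a summand $(13)\langle z\rangle$, in case (b).

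In $\Gamma(srs,rsr)$, three exchanges meet two descents. Using $L_s\langle z\rangle=R_r\langle z\rangle$ and $L_r\langle z\rangle=R_s\langle z\rangle$, they are
$$L_sL_rR_r\langle z\rangle\xrightarrow{\ L_s\gamma_{r,r}\ }L_sR_rR_s\langle z\rangle\xrightarrow{\ \gamma_{s,r}\ }R_rL_sR_s\langle z\rangle\xrightarrow{\ R_r\gamma_{s,s}\ }R_rR_sR_r\langle z\rangle .$$
The outer arrows are in case (b). The middle arrow is evaluated at $R_s\langle z\rangle=\langle sr\rangle\oplus(23)\langle z\rangle$. It is in case (b) on the first summand and in case (c) on the second. The other two maps $\Gamma$ are found by exchanging the roles of $s$ and $r$.

On every coefficient except that of $\langle z\rangle$, both sides of (6.1) are composites of crossings, $f$ and their inverses. So they preserve weights and send basis vectors to basis vectors. The basis vectors of these coefficients have distinct weights, so the two sides agree.

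On the coefficient of $\langle z\rangle$ we have found
$$\Gamma(srs,srs)=\sigma_2^{-1},\qquad \Gamma(srs,rsr)=\sigma_1^{-1}F^{12}\sigma_1^{-1},$$
$$\Gamma(rsr,rsr)=\sigma_2^{-1},\qquad \Gamma(rsr,srs)=\sigma_1^{-1}F^{23}\sigma_1^{-1}.$$
Here $F^{ij}$ is tensored on the left with $(13)$. With $\beta=\sigma_1^{-1}\sigma_2\sigma_1^{-1}$, equation (6.1) becomes
$$F^{23}\,\beta\,F^{12}=\beta^{-1}\qquad\text{on }(13)\oplus(13)(21)(12).\tag{6.2}$$

Comparing weights as before gives $\sigma^3=f_2$ on $(13)(21)$ and on $(13)(32)$. Let $\Omega=\sigma_1\sigma_2^2\sigma_1$, which carries the first letter around the other two. Since $F$ is central and the crossing is natural, $F^{12}=\Omega F^{32}\Omega^{-1}$. On any three-letter word beginning with $(13)$ and ending with $(32)$,
$$\beta\Omega=\sigma_1^{-1}\sigma_2^3\sigma_1=\sigma_2\sigma_1^3\sigma_2^{-1}=\sigma_2f_2\sigma_2^{-1}=f_3 .$$
Using (4.1) for the second equality below, we get
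$$F^{23}\beta F^{12}=F^{23}f_3F^{32}\,\Omega^{-1}=f_3\sigma_2^{-1}f_3\,\Omega^{-1}=f_3\sigma_2^{-1}\beta .$$
Finally we apply the braid relation and slide $f$ back to the initial word $(13)(21)(12)$:
$$f_3\sigma_2^{-1}\beta=f_3\,\sigma_1\sigma_2^{-1}\sigma_1^{-2}=\sigma_1\sigma_2^{-1}\sigma_1^{-2}f_2=\sigma_1\sigma_2^{-1}\sigma_1=\beta^{-1}.$$
This proves (6.2). ∎

From now on we write $y$ for $L_y$ and $T_s$ for $L_s$. For $w\in W$, let $T_w$ be the product of the $T_s$ along a reduced word. Up to isomorphism it does not depend on the word.

**Theorem 6.2.** The direct sums of the objects $tT_w$, for $t\in D$ and $w\in W$, form a unitary fusion category $\mathcal T_k$. The objects $tT_w$ are simple and pairwise non-isomorphic, and $d(tT_w)=q^{\ell(w)}$.

*Proof.* Evaluation at $\langle1\rangle$ is faithful and sends $tT_w$ to $t\langle w\rangle$. So these objects are simple and have no nonzero maps between them. By Corollary 5.3 their sums are closed under composition and duals. ∎

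Let $\mathcal T_J$ be spanned by the $tT_w$ with $w\in W_J$. For $W_J=S_a\times S_b$ it is $\mathcal T_a\boxtimes\mathcal T_b$.

Evaluation at $\langle1\rangle$ is an equivalence $\mathcal T_k\to\mathcal M$. So a reduced product has a *canonical* isomorphism $T_vT_w\cong T_{vw}$, namely the one which is the identity at $\langle1\rangle$. By (a), it is also the identity at $\langle w'\rangle$ whenever $vww'$ is reduced. Hence the canonical isomorphisms are associative.

**Lemma 6.3.** Let $K'\subset S$, and let $x\in W$ satisfy $x(i+1)=x(i)+1$ for all $s_i\in K'$. Put $K=xK'x^{-1}$, and let $X\mapsto{}^xX$ be the equivalence $\mathcal T_{K'}\to\mathcal T_K$ which relabels the coordinates. There are isomorphisms $T_xX\cong{}^xX\,T_x$, natural and multiplicative in $X$, which are the canonical ones when $X=T_w$.

*Proof.* When $T_x$ is applied to $\mathcal M_{K'}$, every letter of $x$ acts as an ascent. So $T_x$ is the relabeling of $\mathcal M_{K'}$ onto the copy of $\mathcal M_K$ indexed by $x$. By (a), its structure maps for $R_y$ and for $R_u$ with $u\in K'$ are identities there.

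By the proof of Lemma 5.2, $T_xX$ and ${}^xX\,T_x$ therefore agree on $\mathcal M_{K'}$, together with these structure maps. The isomorphism which is the identity at $\langle1\rangle$ is then the identity on all of $\mathcal M_{K'}$. Naturality and multiplicativity follow by evaluating at $\langle1\rangle$. ∎

## Chapter 7. The Algebra $B$ and its Bimodules

**Proposition 7.1.** The object $B=B_k=\bigoplus_{w\in W}T_w$ has an algebra structure which extends those of the $B_s$ and is the canonical isomorphism on reduced products. The algebra $B$ and its subalgebras $B_J=\bigoplus_{w\in W_J}T_w$ satisfy the hypotheses of Fact 2.2, and $d(B)=[k]!$.

*Proof.* The canonical isomorphisms make $B$ the free left $B_s$-module on $\bigoplus_{sw>w}T_w$. In the same way they make it a free right $B_u$-module.

These two actions commute. Indeed, consider a double coset with minimal element $m$. If $sm\ne mu$, the corresponding summand of $B$ is $B_sT_mB_u$. If $sm=mu$, it is $B_sT_m$, and by Lemma 6.3 the right action is the right regular action of $B_s$.

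A map $X\otimes B\to B$ commuting with all the right actions is determined by its restriction to $X\otimes1$. Composing left actions along a reduced word gives such a map $T_w\otimes B\to B$, whose restriction is the inclusion of $T_w$. So this map does not depend on the word. These maps define the product. The two triple products commute with the right actions and agree on $B\otimes B\otimes1$, so they are equal.

The component $T_{w^{-1}}\otimes T_w\to1$ of the product is the nested composite of the pairings $T_sT_s\to1$. This follows by induction, since there is no nonzero map $T_{v^{-1}}T_{sv}\to1$. Hence the pairing is nondegenerate. ∎

**Definition 7.2.** Let $\mathcal G_k$ be the category of $B$-$B$ bimodules in $\mathcal T_k$, and put $\mathcal G_0=\mathrm{Hilb}$. Let $\mathcal G_J$ be the category of $B_J$-$B_J$ bimodules in $\mathcal T_J$. For $\pi\in\mathcal G_J$, put $\operatorname{Ind}\pi=B\otimes_{B_J}\pi\otimes_{B_J}B$. For $\pi\in\mathcal G_k$, let $\operatorname{Res}_J\pi$ be the largest summand of $\pi$ lying in $\mathcal T_J$.

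The functors $\operatorname{Ind}$ and $\operatorname{Res}_J$ are adjoint, and they are transitive in $J$. For $W_J=S_a\times S_b$ we have $\mathcal G_J=\mathcal G_a\boxtimes\mathcal G_b$. So they define an adjoint product and coproduct on
$$\mathcal R=\bigoplus_{k\ge0}K_0(\mathcal G_k).$$

**Proposition 7.3.** With the simple objects as its basis, $\mathcal R$ satisfies the hypotheses of Fact 2.4.

*Proof.* It remains to show that the coproduct is multiplicative. Let $I,J\subset S$, $\pi\in\mathcal G_I$ and $\pi'\in\mathcal G_J$. Frobenius reciprocity gives
$$\operatorname{Hom}(\operatorname{Ind}\pi,\operatorname{Ind}\pi')\cong\operatorname{Hom}_{B_I\text{-}B_J}(\pi\otimes_{B_I}B,\ B\otimes_{B_J}\pi').$$
The right side splits according to the double cosets $W_IxW_J$, with $x$ minimal.

Put $K=I\cap xJx^{-1}$ and $K'=x^{-1}Kx$, and let $E=B_KT_x=T_xB_{K'}\subset B$. Every element of the double coset is uniquely a reduced product $vxv'$, with $v'\in W_J$ and with $v\in W_I$ minimal in $vW_K$. So multiplication identifies the corresponding summand of $B$ with $B_I\otimes_{B_K}E\otimes_{B_{K'}}B_J$. By reciprocity again, its contribution is
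$$\operatorname{Hom}_{B_K\text{-}B_{K'}}(\pi\otimes_{B_K}E,\ E\otimes_{B_{K'}}\pi').$$

These two objects are supported on $W_Ix$ and $xW_J$, which meet in $W_Kx$. So we may replace $\pi$ and $\pi'$ by their restrictions to $K$ and $K'$. Lemma 6.3 now gives the Mackey formula
$$\operatorname{Hom}(\operatorname{Ind}\pi,\operatorname{Ind}\pi')\cong\bigoplus_x\operatorname{Hom}_{\mathcal G_K}(\operatorname{Res}_K\pi,\ {}^x\operatorname{Res}_{K'}\pi').$$

When $I$ and $J$ have two blocks each, the double cosets correspond to $2\times2$ matrices of nonnegative integers with the given row and column sums, and $x$ exchanges the two middle blocks. The formula is then exactly the multiplicativity of the coproduct. ∎

## Chapter 8. The Subfactor has Principal Graph $H_{N,k}$

### 8.1 The odd vertices

Let $B_{k-1}\subset B_k$ be the subalgebra belonging to $S_{k-1}$. We will find all simple $B_k$-$B_{k-1}$ bimodules in $\mathcal T_k$.

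Let $\mathscr H_k$ be the real Hecke algebra of $S_k$ with $T_i^2=1+NT_i$, where $T_i=T_{s_i}$. Declare the $T_w$ to be orthonormal, so that multiplication by $T_i$ on either side is self-adjoint. Sending $tT_w$ to $T_w$ defines a ring homomorphism $X\mapsto\overline X$ from $K_0(\mathcal T_k)$ to $\mathscr H_k$, through which $d$ factors. We write $B_k$ also for $\overline{B_k}$. The orthogonal projection $E_m:\mathscr H_k\to\mathscr H_m$ is an $\mathscr H_m$-bimodule map.

Fix $0\le m<k$. Split the reflections $s_i$ with $m<i<k$ into two sets of commuting elements,
$$I=\{s_{k-1},s_{k-3},\dots\},\qquad J=\{s_{k-2},s_{k-4},\dots\}.$$
Put $\Theta_I=\prod_{s\in I}(T_s-1)$, and define $\Theta_J$ likewise. All of these depend on $m$.

**Lemma 8.1.** If $x\in B_k\mathscr H_k\cap\mathscr H_kB_{k-1}$, then
$$d(x)=\sum_{m=0}^{k-1}C_m\;d\big(E_m(\Theta_I\,x\,\Theta_J)\big),\qquad C_m=\frac{[k]!\,[k-1]!}{[m]!^2}\Big(\frac q{[2]}\Big)^{k-m-1}.$$

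*Proof.* For adjacent $s$ and $r$ we have
$$T_r(T_s-1)B_{\{s,r\}}=N\big(T_{sr}+T_{rs}+(N+1)T_{srs}\big),$$
which is symmetric in $s$ and $r$. Hence every $x\in B_k\mathscr H_k$ satisfies $T_{j+1}(T_j-1)x=T_j(T_{j+1}-1)x$.

Put $x_j=E_{k-1}(T_{k-1}\cdots T_j\,x)$ for $j<k$, and put $x_k=E_{k-1}x$. Then $x=\sum_jT_j\cdots T_{k-1}x_j$. Multiplying the relation by $T_{k-1}\cdots T_{j+2}$ and applying $E_{k-1}$ gives
$$x_j-x_{j+1}=T_j(x_{j+1}-x_{j+2})\qquad(j\le k-2).$$
So $d(x_j)=d(x_k)+[k-j]\,d(x')$, where $x'=x_{k-1}-x_k=E_{k-1}((T_{k-1}-1)x)$. Summing with the weights $q^{k-j}$, we obtain
$$d(x)=[k]\,d(E_{k-1}x)+\frac{q\,[k][k-1]}{[2]}\,d(x').$$

Now $x'\in B_{k-2}\mathscr H_{k-1}\cap\mathscr H_{k-1}B_{k-1}$. So the same identity applies to $x'$, with left and right exchanged and with $k-1$ in place of $k$. Iterating gives the formula. ∎

Next we describe the modules over $B_s$. Frobenius reciprocity and the fusion rules of $\mathcal K_s$ show that the free modules $B_st$, for $t\in D$, are simple and distinct. They also show that $B_sT_s=B_s\oplus\kappa_s$, where $\kappa_s$ is simple with underlying object $\tau_sT_s$. We have $\kappa_st\cong\kappa_s$ exactly when $t\in\alpha_s(A)$. The same holds for right modules.

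**Lemma 8.2.** Let $m=0$, so that $I\sqcup J=S$. For each $a\in A$ there is a simple $B_I$-$B_J$ bimodule $\kappa_{k,a}$, supported on $W_IW_J$, with
$$d(\kappa_{k,a})=(Nq)^{k-1},\qquad\langle\overline{\kappa_{k,a}},\Theta_I\Theta_J\rangle=N^{k-1}.$$
These $N$ bimodules are distinct. Every other simple $B_I$-$B_J$ bimodule $M$ supported on $W_IW_J$ has $\langle\overline M,\Theta_I\Theta_J\rangle=0$.

*Proof.* A simple left $B_I$-module $X$ in $\mathcal T_I$ is, up to translation by $D$, a product with one factor $B_s$ or $\kappa_s$ for each $s\in I$. The same is true of a simple right $B_J$-module $Y$ in $\mathcal T_J$. Every simple bimodule in question is a summand of some $XY$.

By reciprocity, $\operatorname{End}(XY)\cong\operatorname{Hom}(X^*\otimes_{B_I}X,\,Y\otimes_{B_J}Y^*)$. Since $\mathcal T_I\cap\mathcal T_J=\mathcal V$, its dimension is the number of $t\in D$ stabilizing both $X$ and $Y$. The subgroups $\alpha_s(A)$ are independent, so $XY$ is simple.

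The inner product of $\overline{XY}$ with $\Theta_I\Theta_J$ is a product over $s\in S$, in which $B_s$ contributes $0$ and $\kappa_s$ contributes $N$. If all factors are of type $\kappa_s$, then $XY$ depends only on the translation modulo the subgroups $\alpha_s(A)$, that is, on the sum $a$ of its coordinates. ∎

For $0\le m<k$, a simple object $\pi\in\mathcal G_m$, and $a\in A$, define
$$V_{\pi,a}=B_k\otimes_{B_m\boxtimes B_I}(\pi\boxtimes\kappa_{k-m,a})\otimes_{B_m\boxtimes B_J}B_{k-1}.$$
Since $Nq=(q-1)[2]$, its dimension is
$$d(V_{\pi,a})=C_mN^{k-m-1}d(\pi)=[k]!\ \frac{\psi_{k-1}}{\psi_m}\,\dim\pi.\tag{8.1}$$

**Proposition 8.3.** The $V_{\pi,a}$ are simple and pairwise non-isomorphic. Every simple $B_k$-$B_{k-1}$ bimodule is one of them.

*Proof.* Let $U$ be a simple $B_k$-$B_{k-1}$ bimodule. On real Grothendieck groups, the forgetful map from left $B_k$-modules is the transpose of the free module map. So its image is the image of left multiplication by $B_k$. The same holds on the right for $B_{k-1}$. Hence Lemma 8.1 applies to $\overline U$.

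For each $m$, restrict $U$ to a $(B_m\boxtimes B_I)$-$(B_m\boxtimes B_J)$ bimodule. Its part supported on $S_m\times W_IW_J$ is a sum of objects $\pi\boxtimes M$, with $\pi\in\mathcal G_m$ and $M$ simple. By Lemma 8.2 for the last $k-m$ coordinates, and by reciprocity,
$$d\big(E_m(\Theta_I\overline U\Theta_J)\big)=N^{k-m-1}\sum_{\pi\in\mathcal G_m,\ a\in A}d(\pi)\dim\operatorname{Hom}(V_{\pi,a},U).$$
Together with Lemma 8.1 and (8.1), this gives
$$d(U)=\sum_{m,\pi,a}d(V_{\pi,a})\dim\operatorname{Hom}(V_{\pi,a},U).$$

Any $V_{\pi,a}$ which contributes to this sum contains $U$. So exactly one contributes, and it is isomorphic to $U$. Since every $V_{\pi,a}$ contains some simple bimodule, the proposition follows. ∎

Define linear functionals on $\mathcal R$ as follows. For $\pi\in\mathcal G_k$, put
$$\delta(\pi)=\frac{\dim\pi}{\psi_k},\qquad \delta_q(\pi)=q^k\delta(\pi),\qquad \nu(\pi)=\sum_a\dim\operatorname{Hom}_{B_I\text{-}B_J}(\kappa_{k,a},\pi).$$
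On the unit of $\mathcal G_0$ we put $\nu=1$. For simple $\pi\in\mathcal G_k$ and $\pi'\in\mathcal G_m$, reciprocity gives
$$\sum_a\,[\pi:V_{\pi',a}]=\sum_{\pi''\in\mathcal G_{k-m}}[\operatorname{Res}\pi:\pi'\boxtimes\pi'']\ \nu(\pi''),\tag{8.2}$$
where the brackets denote multiplicities.

**Corollary 8.4.** The functional $\nu$ is a ring homomorphism. If $p$ is primitive of degree $k$, then $\delta(p)=\nu(p)/(q^k-1)$.

*Proof.* Induction from $\mathcal G_a\boxtimes\mathcal G_b$ multiplies dimensions by $\psi_{a+b}/(\psi_a\psi_b)$. So $\delta$ and $\delta_q$ are ring homomorphisms.

Computing $\dim\pi$ from Proposition 8.3, (8.1) and (8.2) gives $\delta_q=\delta*\nu$, where $*$ is convolution. The ring homomorphisms $\mathcal R\to\mathbb R$ form a group under convolution, so $\nu$ is one of them. Evaluating $\delta_q=\delta*\nu$ at $p$ gives the second claim. ∎

### 8.2 Frobenius–Schur indicators

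Let $w_0$ be the longest permutation. Let $\theta$ act on $W$ by conjugation by $w_0$, and on $D$ by $t\mapsto-w_0t$. It sends $\alpha_s(a)$ to $\alpha_{\theta(s)}(a)$, and it preserves the formulas for $c$, $f$ and $F$. So it is an involutive symmetry of the construction in Chapter 5. It acts on $\mathcal T_k$ and preserves the algebra $B$.

Form the crossed product $\mathcal T_k\oplus\mathcal T_k\theta$. Its $B$-$B$ bimodules form $\mathcal G_k\oplus\mathcal G_k\theta$, where $\theta$ now stands for the invertible bimodule $B\theta$.

**Lemma 8.5.** Every self-dual simple object of $\mathcal T_k\theta$ has indicator $1$.

*Proof.* The object $Y=tT_w\theta$ is self-dual exactly when $tw\theta$ is an involution in the group $(D\rtimes W)\rtimes\langle\theta\rangle$.

If $Y'$ has indicator $1$, then $XY'X^*$ has a symmetric self-duality for every $X$. So each of its self-dual summands of multiplicity one has indicator $1$. We use this to argue by induction on $\ell(w)$.

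If $w=1$, then $\theta(t)=-t$, and $Y\cong X\theta X^*$ with $X=t/2$. Otherwise choose $s$ with $sw<w$. Then also $w\theta(s)<w$.

Suppose that $sw\ne w\theta(s)$. Then $w=sw'\theta(s)$ is a reduced product. So $Y\cong T_sY'T_s$ for the self-dual simple object $Y'={}^st\,T_{w'}\theta$.

Suppose that $sw=w\theta(s)$. Write $t=t'+\alpha_s(a)$ with $t'\in D^s$. The involution $w\theta$ commutes with $s$, so $Y'=t'T_{sw}\theta$ is self-dual. The object
$$T_sY'T_s\cong Y'\oplus\bigoplus_{b\in A}\alpha_s(b)\,t'\,T_w\theta$$
contains $Y$ exactly once. ∎

**Proposition 8.6.** Summing over the simple objects of $\mathcal G_k$ and over the labels of size $k$, we have
$$\sum_\pi(\dim\pi)^2=\sum_\lambda d_\lambda^2,\qquad \sum_\pi\dim\pi\ \ge\ \sum_\lambda d_\lambda .$$
If equality holds in the second formula, then the fusion ring of $\mathcal G_k$ is commutative.

*Proof.* The global dimension of $\mathcal T_k$ is $N^k\sum_wq^{2\ell(w)}$. So the first formula follows from Proposition 3.5.

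Apply Fact 2.3 to the crossed product and to $\mathcal T_k$, and subtract. The object $tT_w\theta$ is self-dual exactly when $y=ww_0$ satisfies $y^2=1$ and $yt=t$. By Lemma 8.5 and Proposition 3.5,
$$\sum_\pi\varepsilon(\pi\theta)\dim\pi=\sum_{y^2=1}N^{\operatorname{cyc}(y)}q^{\binom k2-\ell(y)}=\sum_\lambda d_\lambda .$$
This gives the inequality.

Equality forces every $\pi\theta$ to be self-dual, so that $\pi^*\cong\theta\pi\theta$. Duality is then both an automorphism and an anti-automorphism of the fusion ring. ∎

### 8.3 The even vertices

*Proof of Theorem 4.1.* By Fact 2.4, the simple objects of the categories $\mathcal G_k$ are indexed by functions from cuspidals to partitions. By Corollary 8.4, a cuspidal $o\in\mathcal G_k$ has dimension $\nu(o)\psi_{k-1}$. In particular $\nu(o)$ is a positive integer.

Suppose first that $o\in\mathcal G_e$ is a cuspidal with $\nu(o)=1$. In its copy of $\Lambda$, the homomorphism $\nu$ takes nonnegative integer values on Schur functions, and $\nu(p_1^j)=1$. The only Schur functions occurring just once in $p_1^j$ are $e_j$ and $h_j$. So in degree $j$ the functional $\nu$ is $1$ on one of these two and $0$ on all other Schur functions.

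Choose the identification with $\Lambda$ so that $\nu(h_2)=0$. Since $h_j$ occurs in $h_2h_{j-2}$, we get $\nu(h_j)=0$ for $j\ge2$. Hence $\nu(e_j)=1$ and $\nu(p_j)=(-1)^{j-1}$. Corollary 8.4 gives
$$\delta(p_j)=\frac{(-1)^{j-1}}{q^{je}-1},$$
which is the substitution in (3.1).

We now prove by induction on $k$ that every cuspidal of $\mathcal G_k$ has $\nu=1$, and that their number is the number $c_k$ of orbits of length $k$. Assume this in smaller degrees. Then the non-cuspidal simple objects of $\mathcal G_k$ correspond to the labels of size $k$ supported on shorter orbits, and their dimensions are the $d_\lambda$. The remaining $c_k$ labels have $d_\lambda=\psi_{k-1}$. Subtracting the known terms in Proposition 8.6 leaves
$$\sum_o\nu(o)^2=c_k,\qquad\sum_o\nu(o)\ge c_k,$$
where $o$ runs over the cuspidals of $\mathcal G_k$. So every $\nu(o)$ is $1$, and there are $c_k$ cuspidals. This proves (1). It also gives equality in Proposition 8.6, and hence commutativity.

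The category $\mathcal T_k$ is faithfully graded by $tT_w\mapsto\sum_it_i$, and $B$ has degree zero. So $\mathcal G_k$ inherits a faithful $A$-grading, which is additive under induction. For a cuspidal $o\in\mathcal G_e$, write $|o|=e$ and let $\omega(o)$ be its degree in $A$. All graded components of $\mathcal G_k$ have the same global dimension. By (3.1) and the Cauchy identity $\sum s_\lambda^2=\exp\sum_jp_j^2/j$, this says that
$$\sum_{o:\ |o|\text{ divides }m}|o|\;\chi(\omega(o))^{m/|o|}=0$$
for every $m\ge1$ and every nontrivial character $\chi$ of $A$.

The orbits of $\eta$ satisfy the same equations, because $1+\eta+\dots+\eta^{m-1}$ maps the fixed points of $\eta^m$ onto the fixed points of $\eta$. Together with the numbers $c_m$, these equations determine inductively how many $o$ have given $|o|$ and $\omega(o)$. We may therefore match cuspidals with orbits so that the degree becomes the charge. This proves (2).

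Finally, apply Fact 2.2 to $B_{k-1}\subset B_k$. The index is $[k]!/[k-1]!=[k]$. By Proposition 8.3, the simple $B_k$-$B_{k-1}$ bimodules of degree zero are the $V_{\pi_\mu,-\omega(\mu)}$ with $\|\mu\|<k$.

Let $\lambda$ have size $k$ and charge $0$. By (8.2), the multiplicity of $V_{\pi_\mu,-\omega(\mu)}$ in $\pi_\lambda$ is $\prod_o\nu(s_{\lambda(o)/\mu(o)})$. In each factor $\nu$ is the inner product with $\sum_je_j$. By Pieri's rule the multiplicity is $1$ if every $\lambda(o)/\mu(o)$ is a vertical strip, and $0$ otherwise. So the restriction graph in degree zero is $H_{N,k}$, which is connected by Lemma 3.3.

The unit of $\mathcal G_k$ restricts to the unit of $\mathcal G_1^{\boxtimes k}$, so it is $h_k$ or $e_k$ at the fixed point $0$. Its dimension is $1$, so it is $h_k$, the root. This proves (3). ∎

## Chapter 9. Conclusion

Every Haagerup–Izumi subfactor for an odd cyclic group is the first member of an infinite series, of index $[k]$ and principal graph $H_{N,k}$. The even parts have the character degrees of the general linear groups, evaluated at the quadratic unit $q$.

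The Haagerup subfactor continues to a subfactor of index $8+2\sqrt{13}$. The golden ratio series begins with $A_4$ and "2D2". Its next member has index $5+2\sqrt5$ and the rank seven even part of Example 3.4.

The construction takes the rank one datum as input, so it gives no new values of $N$. It uses a unit of norm $-1$ and does not cover "2221", whose index is a unit of norm $+1$. We have not computed the full fusion rules of $\mathcal G_k$.

## Bibliography

[AH] M. Asaeda and U. Haagerup, *Exotic subfactors of finite depth with Jones indices $(5+\sqrt{13})/2$ and $(5+\sqrt{17})/2$*, Comm. Math. Phys. 202 (1999).

[CGGH] S. Carpi, T. Gaudio, L. Giorgetti and R. Hillier, *Haploid algebras in $C^*$-tensor categories and the Schellekens list*, Comm. Math. Phys. 402 (2023).

[EG] D. E. Evans and T. Gannon, *The exoticness and realisability of twisted Haagerup–Izumi modular data*, Comm. Math. Phys. 307 (2011).

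[EGNO] P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, *Tensor Categories*, AMS, 2015.

[Go] R. Gow, *Properties of the characters of the finite general linear group related to the transpose-inverse involution*, Proc. London Math. Soc. 47 (1983).

[Gr] J. A. Green, *The characters of the finite general linear groups*, Trans. Amer. Math. Soc. 80 (1955).

[GSY] T. Gannon, A. Schopieray and H. Yadav, *On Haagerup–Izumi fusion categories*, arXiv:2609.25185.

[Ha] R. Han, *A Construction of the "2221" Planar Algebra*, Ph.D. thesis, University of California, Riverside, 2010.

[Hu] T.-C. Huang, *Cyclic Haagerup–Izumi fusion categories at every odd order*, arXiv:2609.15986.

[IMP] M. Izumi, S. Morrison and D. Penneys, *Quotients of $A_2*T_2$*, Canad. J. Math. 68 (2016).

[Iz] M. Izumi, *The structure of sectors associated with Longo–Rehren inclusions II. Examples*, Rev. Math. Phys. 13 (2001).

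[Li] Z. Liu, *Composed inclusions of $A_3$ and $A_4$ subfactors*, Adv. Math. 279 (2015).

[LPR] Z. Liu, S. Palcoux and Y. Ren, *Interpolated family of non-isomorphic simple integral fusion rings*, Internat. J. Math. 34 (2023).

[Lu] G. Lusztig, *An involution based left ideal in the Hecke algebra*, Represent. Theory 20 (2016).

[Ma] I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., Oxford, 1995.

[MP] S. Morrison and D. Penneys, *2-supertransitive subfactors at index $3+\sqrt5$*, J. Funct. Anal. 269 (2015).

[Mü] M. Müger, *From subfactors to categories and topology I, II*, J. Pure Appl. Algebra 180 (2003).

[NS] S.-H. Ng and P. Schauenburg, *Frobenius–Schur indicators and exponents of spherical categories*, Adv. Math. 211 (2007).

[Oc] A. Ocneanu, *Quantized groups, string algebras and Galois theory for algebras*, in Operator Algebras and Applications, Vol. 2, Cambridge, 1988.

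[Pe] E. Peters, *A planar algebra construction of the Haagerup subfactor*, Internat. J. Math. 21 (2010).

[Po] S. Popa, *Classification of subfactors: the reduction to commuting squares*, Invent. Math. 101 (1990); *An axiomatization of the lattice of higher relative commutants of a subfactor*, Invent. Math. 120 (1995).

[RW] D. Radchenko and C. Wheeler, *Real quadratic fields and finite quantum dilogarithms I*, arXiv:2609.21892.

[Yo] T. Yokonuma, *Sur la structure des anneaux de Hecke d'un groupe de Chevalley fini*, C. R. Acad. Sci. Paris 264 (1967).

[Ze] A. V. Zelevinsky, *Representations of Finite Classical Groups: A Hopf Algebra Approach*, Lecture Notes in Math. 869, Springer, 1981.

## Appendix A. Calculating the Two Sums

We prove Proposition 3.5. The eigenvalues of $\eta$ are $q$ and $q'=-1/q$. So the number of fixed points of $\eta^m$ is
$$\sum_{o:\ |o|\text{ divides }m}|o|=(q^m-1)(1-q'^{\,m}).\tag{A.1}$$
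Let $P_k=\sum_\lambda(d_\lambda/\psi_k)^2$ and $Q_k=\sum_\lambda d_\lambda/\psi_k$, summed over the labels of size $k$. Put $P(x)=\sum_kP_kx^k$ and $Q(x)=\sum_kQ_kx^k$. We use (3.1), (A.1) and the identities [Ma, I.4 and I.5]
$$\sum_\mu s_\mu^2=\exp\sum_j\frac{p_j^2}j,\qquad\sum_\mu s_\mu=\exp\Big(\sum_{j\text{ odd}}\frac{p_j}j+\sum_j\frac{p_j^2}{2j}\Big).$$

### A.1 The sum of squares

The first identity gives
$$\log P(x)=\sum_m\frac{x^m}m\,\frac{1-q'^{\,m}}{q^m-1},\qquad\text{so}\qquad\frac{P(qx)}{P(x)}=\frac{1+x/q}{1-x}.$$
Comparing coefficients, $(q^k-1)P_k=q^{-1}(q^k+1)P_{k-1}$. Since $Nq=q^2-1$, we obtain
$$\sum_\lambda d_\lambda^2=\psi_k^2P_k=\prod_{i=1}^k\frac{q^{2i}-1}q=N^k\prod_{i=1}^k\frac{q^{2i}-1}{q^2-1}=N^k\sum_{w\in S_k}q^{2\ell(w)} .$$

### A.2 The sum of dimensions

The second identity gives
$$\log Q(x)=\sum_m\frac{x^m}m(1-q'^{\,m})+\sum_m\frac{x^{2m}}{2m}(1-q'^{\,m})\Big(\frac1{q^m-1}-\frac1{q^m+1}\Big).$$
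Therefore
$$\frac{Q(qx)}{Q(x)}=\frac{1-x^2}{1-Nx-x^2}\cdot\frac{1+x^2/q}{1-x^2}=\frac{1+x^2/q}{1-Nx-x^2}.$$
Comparing coefficients, the numbers $\Sigma_k=\psi_kQ_k=\sum_\lambda d_\lambda$ satisfy $\Sigma_0=1$, $\Sigma_1=N$ and
$$\Sigma_k=Nq^{k-1}\,\Sigma_{k-1}+\frac{q^{2k-2}-1}q\,\Sigma_{k-2}.$$

The sum over involutions in Proposition 3.5 has the same initial values, and we check that it satisfies the same recursion. The involutions fixing $k$ contribute the first term. Suppose instead that $y$ exchanges $k$ and $k-i$. Deleting this pair lowers $\ell(y)$ by $2i-1$, lowers $\binom k2$ by $2k-3$, and removes one cycle. So the coefficient of the second term is
$$N\sum_{i=1}^{k-1}q^{2k-2-2i}=\frac{q^{2k-2}-1}q ,$$
as required. ∎
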